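# Regulators of infinite rank on $K_2$ of elliptic and hyperelliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every elliptic curve over $\overline{\mathbb Q}\subset\mathbb C$, the Bloch–Beilinson regulators of classes in $K_2$ along any fixed non-zero cycle span an infinite-dimensional $\mathbb Q$-vector space. The regulator also has image of infinite rank for hyperelliptic curves with a solvable Pell equation and for the Fermat curves. A telescoping identity shows that certain regulators are the values at rational points of one solution of a second-order differential equation. We then prove that the values of such a solution at fractions of denominator at most $N$ span a space of dimension $\gg\log N$.

*2020 Mathematics Subject Classification.* Primary 19F27, 11J72; Secondary 11G55, 11J91.

## 1. Introduction

Let $X$ be a smooth projective curve of genus $g\ge1$ over $\overline{\mathbb Q}\subset\mathbb C$, and let $K_2^T(X)\subset K_2(\overline{\mathbb Q}(X))\otimes\mathbb Q$ be the common kernel of the tame symbols. The regulator of Bloch [Bl] and Beilinson [Be] attaches to $\xi=\sum n_j\{f_j,g_j\}\in K_2^T(X)$ and $\gamma\in H_1(X(\mathbb C),\mathbb R)$ the real number
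$$
r_\gamma(\xi)=\sum_j n_j\int_\gamma\eta(f_j,g_j),\qquad
\eta(f,g)=\log|f|\,d\arg g-\log|g|\,d\arg f .
$$
Up to sign, $r$ is the logarithm of the absolute value of the finer regulator with values in $H^1(X(\mathbb C),\mathbb C^*)\otimes\mathbb Q$; see [Ra]. The finer regulator is expected to be injective on $K_2^T(X)$ (see [Ya, Question 1.1]). Beilinson's conjecture predicts at least $g[L:\mathbb Q]$ independent classes over each number field $L$ of definition. Together, these conjectures imply that the image of the finer regulator has infinite rank. This is the counterpart for curves of Thurston's question on rational relations between hyperbolic volumes [Th, Question 23].

Classes in $K_2^T(X)$ have been constructed from torsion divisors [Bl], [DJZ], from tempered polynomials [RV] and from modular units [Be], [Br]. Their independence is usually established by showing that a real regulator determinant does not vanish, as in [Br] and [LJ]. At one fixed embedding, such an argument detects at most $2g$ independent regulators. To go further one has to prove that certain real numbers are linearly independent over $\mathbb Q$. We know of no curve for which the image was previously shown to have infinite rank.

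**Theorem 1.** *Let $E$ be an elliptic curve over $\overline{\mathbb Q}$ and let $\gamma\in H_1(E(\mathbb C),\mathbb R)$ be non-zero. Then the $\mathbb Q$-vector space $r_\gamma(K_2^T(E))\subset\mathbb R$ has infinite dimension.*

The classes used in the proof exist in a more general setting. Call $X$ a *Pell curve* if it has a model $y^2=F(x)$, with $F$ squarefree of degree $2g+2$, such that
$$
A^2-FB^2=1\qquad\text{for some }A,B\in\overline{\mathbb Q}[x],\ B\ne0. \tag{1}
$$
We rescale $x$ so that $2A$ is monic, and put $u=A+By$. Whenever $A(c)=\cos2\pi t$ with $t\in\mathbb Q$, the symbol $\xi_c=\{x-c,u\}$ lies in $K_2^T(X)$.

**Theorem 2.** *Let $X$ be a Pell curve. For every $\gamma$ outside a proper linear subspace of $H_1(X(\mathbb C),\mathbb R)$ there is a constant $c_0>0$ with the following property. For all large $N$, the numbers*
$$
r_\gamma(\xi_c),\qquad A(c)=\cos2\pi t,\quad t\in\mathbb Q\text{ of denominator at most }N,
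$$
*span a $\mathbb Q$-vector space of dimension at least $c_0\log N$.*

**Corollary 1.** *The regulator has image of infinite rank for every curve over $\overline{\mathbb Q}$ that covers a Pell curve. This includes the Fermat curves of degree at least $3$ and all curves whose Jacobian has an elliptic factor.*

One special case can be stated without $K$-theory.

**Corollary 2.** *For each real algebraic $k>2$, the integrals*
$$
\int_0^\pi\log\Bigl(\sqrt{k+2\cos\psi}+\sqrt{k+2\cos\theta}\Bigr)\,d\psi,\qquad\theta\in\pi\mathbb Q, \tag{2}
$$
*span an infinite-dimensional $\mathbb Q$-vector space.*

In the degenerate case $k=2$, $\theta=0$, the integral (2) is four times Catalan's constant.

All these results follow from a Diophantine statement. An algebraic differential is *of the second kind* if it has no residues on its Riemann surface. It is *exact* if it is the differential of an algebraic function. Neither property changes on passing to a finite cover.

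**Theorem 3.** *Let $\varphi$ be analytic on an open interval $I\subset\mathbb R$ and satisfy*
$$
\varphi''(t)=a(e^{2\pi it}), \tag{3}
$$
*where $a(z)$ is a finite $\mathbb C$-linear combination of functions algebraic over $\overline{\mathbb Q}(z)$. Suppose that $a(z)\,dz/z$ is of the second kind and is not exact. Then there is $c_0>0$ such that, for all large $N$, the values of $\varphi$ at the rational points of $I$ of denominator at most $N$ span a $\mathbb Q$-vector space of dimension at least $c_0\log N$.*

The proof of Theorem 3 follows the pattern of the Schneider–Lang method [La]. It uses three known tools:

- the denominator estimate for products of $G$-functions (see [An]);
- a multiplicity estimate of Bertrand–Beukers type [BB];
- the approach to Schwarz lemmas through Riesz masses of Bombieri and Lang [BL].

Siegel's lemma and a multiplicity estimate are also the means by which Fischler [Fi] bounds the dimension of the span of odd zeta values. We prove the versions of these tools that we need.

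The feature specific to (3) is that there are about $Q^2$ roots of unity of order at most $Q$, each of degree at most $Q$. The obstacle is that nothing is assumed about the values of $\varphi'$. We remove these values by working at the point $\tau$ with $\varphi(t)-(t-\tau)\varphi'(t)$. The resulting dependence on $\tau$ is polynomial, and it costs little in the Schwarz lemma.

## 2. Differential equation for the regulator

Let $X$ be a Pell curve with involution $\iota\colon(x,y)\mapsto(x,-y)$. From (1) we have
$$
u\circ\iota=u^{-1},\qquad u+u^{-1}=2A,\qquad \frac{du}u=\frac{h(x)\,dx}y,
$$
where $h=A'/B$. This is a polynomial, because $B$ divides $2AA'=(FB^2)'$ and is prime to $A$.

**Lemma 1.** *If $A(c)=\cos 2\pi t$ with $t\in\mathbb Q$, then $\xi_c\in K_2^T(X)$.*

*Proof.* The function $u$ is a unit on the affine curve, and it takes the values $e^{\pm2\pi it}$ above $x=c$. At the two points at infinity, $u\sim x^{\pm\deg A}$, so the tame symbols there are $\pm1$. Thus all tame symbols are roots of unity. ∎

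Represent $\gamma$ by a real combination of loops avoiding the points at infinity and the points with $y=0$. Let $\alpha$ be the real harmonic form whose period along each cycle $\delta$ is the intersection number $\delta\cdot\gamma$. For a point $P=(c,y_P)$ with $P,\iota P\notin\gamma$, put
$$
\Psi(P)=\frac{y_P}{h(c)}\int_\gamma\frac{h(x)\,dx}{(x-c)y}.
$$

**Lemma 2.** *The differential $d\Psi$ extends to a meromorphic differential $\beta$ on $X$, which is a $\mathbb C$-linear combination of differentials defined over $\overline{\mathbb Q}$. It is of the second kind, and its cohomology class is $\pm4\pi i\alpha$.*

*Proof.* Since $(h(x)-h(c))/(x-c)$ is a polynomial, $\Psi$ differs from
$$
\Pi(P)=\int_\gamma\frac{y_P\,dx}{(x-c)y}
$$
by a $\mathbb C$-linear combination of functions in $\overline{\mathbb Q}(X)$. Differentiation verifies the telescoping identity, which goes back to Weierstrass,
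$$
\frac{\partial}{\partial c}\,\frac{y_P}{(x-c)y}+\frac{\partial}{\partial x}\,\frac{y}{(x-c)y_P}=\frac{H(x,c)}{y\,y_P},
$$
where
$$
H(x,c)=\frac{\frac12(F'(x)+F'(c))(x-c)-F(x)+F(c)}{(x-c)^2}\in\overline{\mathbb Q}[x,c].
$$
Integration over $\gamma$ gives
$$
d\Pi=\Bigl(\int_\gamma H(x,c)\frac{dx}y\Bigr)\frac{dc}{y_P},
$$
and the first assertion follows.

The integrand of $\Pi$ has residues $1$ and $-1$ at $P$ and $\iota P$. Continuation along a closed path $\delta$ therefore changes $\Pi$ by
$$
\pm2\pi i\,(\delta\cdot\gamma-\iota\delta\cdot\gamma)=\pm4\pi i\,\delta\cdot\gamma,
$$
because $\iota$ acts as $-1$ on homology. This determines the periods of $\beta$ and shows that its residues vanish. ∎

Consider a small arc $P(t)=(c(t),y_{P(t)})$, $t\in I$, of the real curve $|u|=1$, parametrised so that $u(P(t))=e^{2\pi it}$. We assume that $y$ and $h$ do not vanish on it, and that $\gamma$ avoids both the arc and its image under $\iota$. Set
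$$
\varphi(t)=\int_\gamma\eta(x-c(t),u). \tag{4}
$$
By Lemma 1, $\varphi(t)=r_\gamma(\xi_{c(t)})$ for rational $t$. We write $*$ for the Hodge star.

**Lemma 3.** *If the restriction of $*\alpha$ to the arc is not identically zero, then the function (4) satisfies the hypotheses of Theorem 3.*

*Proof.* Put $f=x-c(t)$. Differentiate (4) and integrate the second term of $\eta$ by parts. Using $c'(t)=2\pi i\,y_{P(t)}/h(c(t))$, we find
$$
\varphi'(t)=\operatorname{Im}\int_\gamma\frac{\partial_tf}{f}\,\frac{du}u=-2\pi\operatorname{Re}\Psi(P(t)).
$$

Extend $P(t)$ holomorphically to a neighbourhood of $I$. For $f_1\in\overline{\mathbb Q}(X)$, the functions $f_1(P(t))$ and $\overline{f_1(P(\bar t))}$ are algebraic over $\overline{\mathbb Q}(z)$, where $z=e^{2\pi it}$. Let $Z$ be the compact Riemann surface of the field they generate over $\mathbb C$. It carries a holomorphic map $p\colon Z\to X$ and an antiholomorphic map $\tilde p\colon Z\to X$, given locally by $P(t)$ and $P(\bar t)$. Then
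$$
\varphi''(t)\,dt=-\pi\bigl(p^*\beta+\overline{\tilde p^*\beta}\bigr).
$$
By Lemma 2, this is an equation of the shape (3). Its right-hand side is of the second kind, with cohomology class $\pm4\pi^2i\,(p^*\alpha-\tilde p^*\alpha)$.

Suppose that this differential is exact. The harmonic forms $p^*\alpha$ and $\tilde p^*\alpha$ are then cohomologous, hence equal. Applying the Hodge star of $Z$ gives $p^*(*\alpha)=-\tilde p^*(*\alpha)$. Since $p=\tilde p$ for real $t$, the form $*\alpha$ vanishes along the arc, contrary to the assumption. ∎

We now deduce the other results of the introduction from Theorem 3.

*Proof of Theorem 2.* Fix an arc as above. If $\alpha$ and $*\alpha$ both vanish along it, then so does the holomorphic form $\alpha+i*\alpha$, and hence $\alpha=0$. Therefore the classes $\gamma$ for which $*\alpha$ vanishes along the arc form a proper subspace. For all other $\gamma$, apply Lemma 3 and Theorem 3. ∎

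*Proof of Theorem 1.* Write $E(\mathbb C)=\mathbb C/\Omega$ with algebraic invariants $g_2,g_3$, and denote the coordinate on $\mathbb C$ by $s$. Take $R\in\mathbb Q\Omega$ with $2R\notin\Omega$, and an integer $d\ge1$ with $2dR\in\Omega$. Let $\eta_\Omega$ be the $\mathbb R$-linear extension of the quasi-period map. The functions
$$
x=\frac1{\wp(s)-\wp(R)},\qquad
u=\Bigl(\frac{\sigma(R+s)}{\sigma(R-s)}\Bigr)^de^{-2d\,\eta_\Omega(R)s}
$$
are elliptic, the second by Legendre's relation. Both are defined over $\overline{\mathbb Q}$; for $u$ this holds because its divisor is algebraic and $u(0)=1$.

The function $u$ is regular away from the poles $\pm R$ of $x$, and $u(s)u(-s)=1$. It therefore gives a solution of (1) on the quartic model with coordinate $x$, so $E$ is a Pell curve.

The curve $|u|=1$ passes through $s=0$, where
$$
u'(0)=2d\,(\zeta(R)-\eta_\Omega(R))=\frac{2d}R\,(1+o(1))\qquad(R\to0).
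$$
For small $R$ this curve is thus smooth at $0$, and its tangent is nearly parallel to $iR$. The non-zero translation-invariant form $*\alpha$ vanishes in only one direction. Since $\mathbb Q\Omega$ is dense, we can choose $R$ so that the tangent has another direction. Lemma 3 and Theorem 3 then apply to a small arc near $0$. ∎

*Proof of Corollary 1.* Let $\pi_0\colon X'\to X$ be a covering of a Pell curve. Then $r_{\gamma'}(\pi_0^*\xi)=r_{\pi_{0*}\gamma'}(\xi)$, and $\pi_{0*}$ is surjective on real homology. So Theorem 2 gives the first assertion.

We have just seen that elliptic curves are Pell curves. The Fermat curve $X_1^n+X_2^n=1$ maps to $v^2=1-4w^n$ by $v=X_1^n-X_2^n$, $w=X_1X_2$. For $n\ge3$ the latter is a Pell curve, with $x=1/w$ and $u=(1+v)/(1-v)$. ∎

*Proof of Corollary 2.* Take $2A=x^2-k$, $B=1$ and $F=A^2-1$. The curve $|u|=1$ consists of the two ovals
$$
\gamma_\pm\colon\quad x=\pm\sqrt{k+2\cos\psi},\quad u=e^{i\psi}.
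$$
They are disjoint and homologically non-trivial on a torus, hence homologous up to sign. For $\gamma=\gamma_+$ we get $\int_{\gamma_-}*\alpha=\pm\int_X\alpha\wedge*\alpha\ne0$, so Lemma 3 and Theorem 3 apply to an arc of $\gamma_-$. For $c=-\sqrt{k+2\cos\theta}$, the number $r_\gamma(\xi_c)$ is twice the integral (2). ∎

## 3. Linear forms in the values at rational points

In this section we prove Theorem 3. Throughout, $z=e^{2\pi it}$. The *house* of an algebraic number is the largest modulus of its conjugates.

Write
$$
a=4\pi^2\sum_{l=1}^m\nu_la_l,
$$
with $\nu_l\in\mathbb C$ and $a_l$ algebraic over $\overline{\mathbb Q}(z)$. There are a number field $K\ni i$ and an algebraic function $v(z)$, with monic minimal polynomial $f(z,v)\in\mathcal O_K[z][v]$ of degree $\delta$, such that
$$
a_l\in\Delta(z)^{-1}\mathcal O_K[z,v]\qquad(1\le l\le m).
$$
Here $\Delta\in\mathcal O_K[z]$ is a non-zero multiple of the discriminant of $f$.

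After shrinking $I$, we may assume that $I=(t_0-5r,t_0+5r)$ with $r<1/10$, and that on the disc $|t-t_0|<5r$ the functions $\varphi$ and $v$ are holomorphic and $\Delta(z)\ne0$. The positive constants $c_j,C_j$ below depend only on these data.

Let $S(Q)$ be the set of fractions in $[t_0-r,t_0+r]$ of denominator at most $Q$. For large $Q$,
$$
c_1Q^2\le|S(Q)|\le Q^2 .
$$

Let $\kappa$ be a large integer depending only on the same data. For an arbitrary integer $D\ge1$, put
$$
T=60D,\quad k=\kappa T,\quad W=\kappa^{2D},\quad
Y=\binom{k+T}{T},\quad\Lambda=\binom{k+D-1}{D-1}.
$$

Let $\Sigma\subset\mathbb C^*$ be a finite set containing the branch points of $a$ in $\mathbb C^*$. Choose fractions $r_1,\dots,r_T\in[0,r)$ such that, with $e_j=e^{2\pi ir_j}$, the sets $e_j^{-1}\Sigma$ are pairwise disjoint. Each choice excludes at most $|\Sigma|^2$ later ones, so we can take a common denominator $q\le C_1T$. If $\kappa$ is large enough, then for every $D\ge1$ we have
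$$
W^{30}\le Y\le W^{31},\qquad \Lambda\le W,\qquad k+1\le W,\qquad [K:\mathbb Q]\,q\,\delta^T\le W. \tag{5}
$$

We shall derive a contradiction from the following assumption.

> **(H)** There are numbers $\theta_1=1,\theta_2,\dots,\theta_D$ whose $\mathbb Q$-span contains $\nu_1,\dots,\nu_m$ and all $\varphi(t)$ with $t\in I$ rational of denominator at most $W^{41}$.

This will show that the dimension in Theorem 3 is at least $D-m$ for $N=\kappa^{82D}$, which is enough.

The parameter $n$ below tends to infinity with everything else fixed, and $O(1)$ means a quantity bounded independently of $n$.

Our basic functions are
$$
\Phi_j(\tau,t)=\varphi(t+r_j)-(t-\tau)\varphi'(t+r_j),\qquad j=1,\dots,T.
$$
Their derivative in $t$ is $-(t-\tau)\,a(e_jz)$. Hence, with $\omega=e^{2\pi i\tau}$,
$$
\Phi_j(\tau,t)=\varphi(\tau+r_j)+\sum_{l=1}^m\nu_lG_{jl},\qquad
G_{jl}=\int_\omega^z\log\frac{z'}\omega\;a_l(e_jz')\,\frac{dz'}{z'}. \tag{6}
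$$

**Lemma 4.** *For each fixed $\tau$, the functions $\Phi_1,\dots,\Phi_T$ of $t$ are algebraically independent over $\mathbb C(z)$.*

*Proof.* Put $\mathcal F=\mathbb C(z,a(e_1z),\dots,a(e_Tz))$. The function $t$ is transcendental over $\mathcal F$, and the derivatives of the $\Phi_j$ lie in $\mathcal F(t)$.

Ostrowski's theorem [Os] states that, if primitives of elements of a differential field with constants $\mathbb C$ are algebraically dependent over it, then a non-trivial $\mathbb C$-linear combination of them lies in that field. So suppose that $\sum\epsilon_j\Phi_j\in\mathcal F(t)$ with, say, $\epsilon_1\ne0$, and put $b=\sum\epsilon_ja(e_jz)$.

Differentiation raises the order of a pole at any irreducible polynomial of $\mathcal F[t]$. Hence $\sum\epsilon_j\Phi_j$ is a polynomial $\sum b_\mu(t-\tau)^\mu$ with $b_\mu\in\mathcal F$. Comparing coefficients in its derivative, we get
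$$
b_1'+2b_2=-b,\qquad b_\mu'+(\mu+1)b_{\mu+1}=0\quad(\mu\ge2).
$$
A degree greater than $2$ would force $t\in\mathcal F$. So $b_2$ is constant. Since $b\,dt$ has no residues whereas $dt=dz/(2\pi iz)$ does, we have $b_2=0$. Therefore
$$
\sum_j\epsilon_j\,a(e_jz)\,dt=-db_1. \tag{7}
$$

Let $\mathcal B=\bigcup_\mu\mathbb C(z^{1/\mu})$. Let $\mathcal F_1$ and $\mathcal F'$ be the Galois closures over $\mathcal B$ of $\mathcal B(a(e_1z))$ and $\mathcal B(a(e_jz):j\ge2)$. By the choice of the $e_j$, their intersection is unramified over $\mathbb C^*$, so it equals $\mathcal B$. Thus
$$
\operatorname{Gal}(\mathcal F_1\mathcal F'/\mathcal F_1)\simeq\operatorname{Gal}(\mathcal F'/\mathcal B).
$$
Averaging (7) over this group shows that $\epsilon_1a(e_1z)\,dt+\tilde b\,dt$ is exact for some $\tilde b\in\mathcal B$. The differential $\tilde b\,dt$ then has no residues. It lives on a rational curve, so it is exact. Hence $a(e_1z)\,dt$ is exact, contrary to the hypothesis of Theorem 3. ∎

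Let $\tau\in S(W^{40})$. By (H), we can fix rational linear forms in indeterminates $\Theta=(\Theta_1,\dots,\Theta_D)$ whose values at $\theta=(\theta_1,\dots,\theta_D)$ are the numbers $\nu_l$ and $\varphi(\tau+r_j)$. The forms $\hat\nu_l(\Theta)$ representing the $\nu_l$ are chosen independently of $\tau$.

Substituting these forms in (6) gives linear forms $\hat\Phi_j^\tau$ in $\Theta$. For $\mathbf a\in\mathbb Z_{\ge0}^T$ with $|\mathbf a|\le k$, expand
$$
\Theta_1^{k-|\mathbf a|}\prod_{j=1}^T(\hat\Phi^\tau_j)^{\mathbf a_j}=\sum_{|\mathbf b|=k}\Theta^{\mathbf b}\,\Phi^\tau_{\mathbf a,\mathbf b}(z).
$$
There are $Y$ indices $\mathbf a$ and $\Lambda$ indices $\mathbf b$.

Let $K_\tau$ be the field generated over $K$ by $\omega$, the $e_j$ and the $v(e_j\omega)$. By (5),
$$
[K_\tau:\mathbb Q]\le WQ\qquad\text{for }\tau\in S(Q). \tag{8}
$$
At $\tau$ we use the local parameter $w$ defined by
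$$
z=\omega(1+\Delta_\tau w),\qquad\Delta_\tau=\prod_{j=1}^T\Delta(e_j\omega)^2.
$$
The number $\Delta_\tau$ is a non-zero algebraic integer of house at most $C_2^T$.

**Lemma 5.** *For large $n$ there is a positive integer $M\le e^{Wn/3}$ with the following property. For all $\tau\in S(W^{40})$, all $\mathbf a,\mathbf b$ and all $0\le\mu<W^{45}n$, the first $n$ Taylor coefficients in $w$ of $Mz^\mu\Phi^\tau_{\mathbf a,\mathbf b}$ are integers of $K_\tau$ of house at most $e^{Wn/3}$.*

*Proof.* We first make Eisenstein's argument uniform in the root of unity $z_0=e_j\omega$. Put $v_0=v(z_0)$ and substitute
$$
z_0\bigl(1+\Delta(z_0)^2w_1\bigr),\qquad v_0+\Delta(z_0)s
$$
for the two variables in $f=0$. The derivative $f_v$ divides $\Delta$ in $\mathcal O_K[z,v]/(f)$. After division by $\Delta(z_0)f_v(z_0,v_0)$, the equation therefore becomes
$$
s=U(z_0,v_0;w_1,s).
$$
Here $U$ is a fixed polynomial over $\mathcal O_K$, each of whose terms is divisible by $w_1$ or by $s^2$.

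The algebraic integers $z_0,v_0$ have bounded house. Hence $s$ is a power series in $w_1$ with integral coefficients, and all its conjugates have one fixed convergent majorant. The same is true of the corresponding expansion of $\Delta(z_0)a_l$.

It follows that the conjugates of the series $G_{jl}(w)$ converge and are bounded on $|w|\le C_3^{-T}$. Moreover, by (6), the coefficient of $w^p$ in $G_{jl}$ becomes integral after multiplication by $d_p^2$, where $d_p=\operatorname{lcm}(1,\dots,p)\le3^p$.

If $p_1\ge p_2\ge\cdots$ have sum at most $n$, then $p_j\le n/j$. So the first $n$ coefficients of any product of at most $k$ series $G_{jl}$ have the common denominator
$$
\bigl(d_nd_{\lfloor n/2\rfloor}\cdots d_{\lfloor n/k\rfloor}\bigr)^2\le9^{\,n(1+\log k)}.
$$
Let $M$ be this integer, multiplied by a fixed integer that clears the denominators coming from the chosen rational linear forms.

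Finally, the first $n$ coefficients of $z^\mu$ are algebraic integers of house at most $(eW^{45}C_2^T)^n$. All these bounds are at most $\exp(C_4Dn\log\kappa+O(1))$, and the lemma follows because $\kappa$ is large. ∎

The next lemma is a Schwarz lemma for a function that varies with the point at which it vanishes.

**Lemma 6.** *Let $R(\tau,t)=\sum_{e=0}^k\tau^eR_e(t)$, where the $R_e$ are holomorphic on $|t-t_0|\le3r$, and put $\|R(t)\|=\max_e|R_e(t)|$. Suppose that $Q^2\ge C_5k$ and that, for each $\tau\in S(Q)$, the function $R(\tau,\cdot)$ vanishes to order at least $n$ at $\tau$. Then*
$$
\max_{|t-t_0|\le2r}\|R(t)\|\le\exp\Bigl(-c_2\frac{Q^2}k\,n+O(1)\Bigr)\max_{|t-t_0|\le3r}\|R(t)\|,
$$
*where $O(1)$ does not depend on $R$ or $n$.*

*Proof.* We may assume that $R\ne0$. Let $\mathfrak m$ be the Riesz measure of the subharmonic function $\psi=\log\|R\|$.

Divide $S(Q)$ into groups of $k+1$ consecutive points, discarding the remainder. There are $\gg Q^2/k$ groups. Their convex hulls are disjoint, and each has length at least $k/Q^2$. At least half of the hulls have length at most $\ell=C_6k/Q^2$. The union $J$ of these short hulls therefore has measure at least $c_3$. Put $\rho=3\ell$; then $\rho\le r$ if $C_5$ is large.

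Let $t\in J$, and let $\psi_\rho(t)$ be the mean of $\psi$ on the circle of radius $\rho$ about $t$. For each $\tau$ in the group whose hull contains $t$, Jensen's formula gives
$$
\log|R(\tau,t)|\le\psi_\rho(t)-n+O(1).
$$
Lagrange interpolation in $\tau$ at these $k+1$ points gives the same bound for $\psi(t)$. Thus
$$
\int\log^+\frac\rho{|t-t'|}\,d\mathfrak m(t')=\psi_\rho(t)-\psi(t)\ge n-O(1).
$$
Integrate this over $t\in J$. Since $\int_{\mathbb R}\log^+(\rho/|t-t'|)\,dt\le2\rho$, we obtain
$$
\mathfrak m\{|t'-t_0|\le2r\}\ge\frac{c_3n}{2\rho}-O(1).
$$
The Green function of the disc of radius $3r$ is at least $\log(13/12)$ at any two points of the concentric disc of radius $2r$. The Poisson–Jensen formula completes the proof. ∎

**Lemma 7.** *For large $n$ there are polynomials $P_{\mathbf a}\in\mathbb Z[z]$, not all zero and of degree less than $W^{45}n$, with the following property. For $\tau\in S(W^{40})$, write*
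$$
M\sum_{\mathbf a}P_{\mathbf a}(z)\,\Phi^\tau_{\mathbf a,\mathbf b}(z)=\sum_{p\ge0}\ell^\tau_{p,\mathbf b}\,w^p .
$$
*Then, for $p<n$, the numbers $\ell^\tau_{p,\mathbf b}$ are integers of $K_\tau$ of house at most $e^{Wn}$, and*
$$
\Bigl|\sum_{\mathbf b}\ell^\tau_{p,\mathbf b}\,\theta^{\mathbf b}\Bigr|\le\exp(-W^{46}n). \tag{9}
$$

*Proof.* Put $Q=W^{24}$. We impose the equations $\ell^\tau_{p,\mathbf b}=0$ for $\tau\in S(Q)$, $p<n$ and all $\mathbf b$. By (5) and (8), the degrees of their coefficient fields add up to at most
$$
Q^2\cdot n\cdot\Lambda\cdot WQ\le W^{74}n.
$$
The number of unknown coefficients is $N_0=YW^{45}n\ge W^{75}n$.

A field of degree $d$ has at most $(5B)^d$ integers of house at most $B$, for $B\ge1$. Lemma 5 and the box principle therefore give a non-zero integral solution with coefficients at most $6N_0e^{Wn/3}$ in modulus. The bound for the houses follows from Lemma 5.

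Now consider
$$
R(\tau,t)=\sum_{\mathbf a}P_{\mathbf a}(e^{2\pi it})\prod_j\Phi_j(\tau,t)^{\mathbf a_j}.
$$
It is a polynomial in $\tau$ of degree at most $k$. By the imposed equations, it satisfies the vanishing hypothesis of Lemma 6. On $|t-t_0|\le3r$ we have $\|R\|\le\exp(3W^{45}n)$. Since $\kappa$ is large, $c_2Q^2/k\ge W^{47}$. Hence
$$
\|R(t)\|\le\exp(-3W^{46}n)\qquad\text{for }|t-t_0|\le2r.
$$
For any $\tau\in S(W^{40})$, the sum in (9) is the coefficient of $w^p$ in $MR(\tau,t)$. The circle $|w|=C_7^{-T}$ corresponds to points with $|t-\tau|\le r$, and Cauchy's inequality on it gives (9). ∎

**Lemma 8.** *There is a neighbourhood $\mathcal U$ of $(\theta^{\mathbf b})_{\mathbf b}$ in $\mathbb C^\Lambda$, independent of $n$, with the following property. For each large $n$ there is $\tau\in S(W^{40})$ such that the linear forms*
$$
\sum_{\mathbf b}\ell^\tau_{p,\mathbf b}\,\lambda_{\mathbf b},\qquad0\le p<n,
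$$
*have no common zero $\lambda\in\mathcal U$.*

*Proof.* By Lemma 4, for each $\tau$ the $Y$ functions $\sum_{\mathbf b}\lambda_{\mathbf b}\Phi^\tau_{\mathbf a,\mathbf b}$ are linearly independent over $\mathbb C(z)$ when $\lambda=(\theta^{\mathbf b})$. They lie in a fixed finite-dimensional $\mathbb C(z)$-space. Their independence is thus expressed by the non-vanishing of a minor which is polynomial in $\lambda$. So they remain independent on a neighbourhood $\mathcal U$, which can be taken the same for the finitely many $\tau$. Consequently
$$
R_{\tau,\lambda}:=\sum_{\mathbf a,\mathbf b}P_{\mathbf a}\lambda_{\mathbf b}\Phi^\tau_{\mathbf a,\mathbf b}\not\equiv0\qquad(\lambda\in\mathcal U). \tag{10}
$$
It remains to find $\tau$ for which all these functions have order less than $n$ at $\omega$.

Adjoin to $\mathbb C(z)$ formal roots $V_j$ of $f(e_jz,V_j)=0$ and indeterminates $L,\Theta_1,\dots,\Theta_D,Z_1,\dots,Z_T$. Extend $\partial=d/dz$ to this ring by
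$$
\partial L=\frac1z,\qquad\partial\Theta=0,\qquad
\partial Z_j=\frac Lz\sum_l\hat\nu_l(\Theta)\,a_l(e_jz),
$$
where $a_l(e_jz)$ is expressed through $V_j$. Let $\mathcal M$ be the $\mathbb C(z)$-span of the monomials
$$
V_1^{p_1}\cdots V_T^{p_T}L^eZ^{\mathbf a}\Theta^{\mathbf b},\qquad p_j<\delta,\quad|\mathbf a|+|\mathbf b|=k,\quad e+|\mathbf a|\le k .
$$
This space is stable under $\partial$ and does not depend on $n$. Its dimension is at most $\delta^T(k+1)Y\Lambda\le W^{34}$. The matrix of $\partial$ has no pole at any of the points $\omega=e^{2\pi i\tau}$.

Put
$$
P=\sum_{\mathbf a}P_{\mathbf a}Z^{\mathbf a}\Theta_1^{k-|\mathbf a|}\in\mathcal M.
$$
Let $\mathcal N$ be the span of $P$ and all its derivatives, with basis $P,\partial P,\dots,\partial^{s-1}P$. Choose a non-zero $s\times s$ minor $\mathcal W$ of the coordinates of these $s$ vectors. It is a rational function, regular at all our points $\omega$, whose numerator has degree at most $W^{79}n+O(1)$. Since $|S(W^{40})|\ge2W^{79}$, there is a $\tau$ with
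$$
\operatorname{ord}_\omega\mathcal W\le n/2+O(1). \tag{11}
$$

Fix this $\tau$. Let $\mathcal O$ be the local ring of $\mathbb C(z)$ at $\omega$, and let $\mathcal M_{\mathcal O}$ be the $\mathcal O$-span of the monomials. The module $\mathcal N\cap\mathcal M_{\mathcal O}$ is free and stable under $\partial$; let $E_1,\dots,E_s$ be a basis. Let $\mathcal C$ be the matrix over $\mathcal O$ expressing $P,\dots,\partial^{s-1}P$ in this basis. Then $\det\mathcal C$ divides $\mathcal W$ in $\mathcal O$.

For $\lambda\in\mathcal U$, make the substitutions
$$
V_j\mapsto v(e_jz),\qquad L\mapsto\log(z/\omega),\qquad Z_j\mapsto\hat\Phi_j^\tau,
$$
and then replace each monomial $\Theta^{\mathbf b}$ of degree $k$ by $\lambda_{\mathbf b}$. This defines an $\mathcal O$-linear map from $\mathcal M_{\mathcal O}$ to the holomorphic germs at $\omega$. It commutes with differentiation and sends $P$ to $R_{\tau,\lambda}$.

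The images of $E_1,\dots,E_s$ solve a linear differential system regular at $\omega$. By (10) they are not all identically zero, so they do not all vanish at $\omega$. Cramer's rule now gives
$$
\operatorname{ord}_\omega R_{\tau,\lambda}\le\operatorname{ord}_\omega\det\mathcal C+s-1.
$$
By (11), this is less than $n$ when $n$ is large. ∎

We finish as in Siegel's linear independence criterion. Take $\tau$ from Lemma 8. The field $K_\tau$ is totally complex, of degree $d\le W^{41}$ by (8). Put
$$
\varepsilon=\exp(-W^{42}n),\qquad\mathbf b_0=(k,0,\dots,0),
$$
so that $\theta^{\mathbf b_0}=1$. Consider the inequalities
$$
|\lambda_{\mathbf b_0}|\le\varepsilon^{-\Lambda},\qquad
|\lambda_{\mathbf b}-\theta^{\mathbf b}\lambda_{\mathbf b_0}|\le\varepsilon\quad(\mathbf b\ne\mathbf b_0)
$$
at the given complex place of $K_\tau$, together with $|\lambda_{\mathbf b}|\le1/2$ for all $\mathbf b$ at the other infinite places. They define a convex symmetric body whose volume is a constant times $\varepsilon^{-2}$. Only finitely many fields $K_\tau$ occur. Hence, for large $n$, Minkowski's theorem gives a non-zero solution $\lambda\in\mathcal O_{K_\tau}^\Lambda$.

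If $\lambda_{\mathbf b_0}$ were zero, every $\lambda_{\mathbf b}$ would have house less than $1$ and would vanish. Thus $\lambda_{\mathbf b_0}\ne0$, and taking its norm shows that $|\lambda_{\mathbf b_0}|\ge1$. Therefore $\lambda/\lambda_{\mathbf b_0}\in\mathcal U$ for large $n$.

By Lemma 8, the algebraic integer
$$
\Xi=\sum_{\mathbf b}\ell^\tau_{p,\mathbf b}\,\lambda_{\mathbf b}
$$
is non-zero for some $p<n$. By Lemma 7 and $\Lambda\le W$,
$$
|\Xi|\le\varepsilon^{-\Lambda}e^{-W^{46}n}+\Lambda\varepsilon e^{Wn}\le2\Lambda\varepsilon e^{Wn}.
$$
At the other infinite places, the modulus of $\Xi$ is at most $\Lambda e^{Wn}$. Hence
$$
1\le|N_{K_\tau/\mathbb Q}(\Xi)|\le(2\Lambda)^d\varepsilon^2e^{Wdn}\le(2\Lambda)^d\exp(-W^{42}n),
$$
which is impossible for large $n$. So (H) fails for every $D$, and Theorem 3 is proved. ∎

## 4. Concluding remarks

Theorem 2 involves about $N^2$ classes, so the bound $c_0\log N$ is presumably far from the truth. The logarithm comes from the factor $\delta^T$ in (5): each translate of $\varphi$ brings a new algebraic function into the field $K_\tau$.

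We do not prove that the regulator is injective, nor that any one prescribed regulator is irrational. We also make no claim that the classes $\xi_c$ extend to a regular model over a ring of integers.

Curves that cover no Pell curve are not treated here. The Pell equation is used only in Section 2, to produce a family of symbols whose tame symbols are torsion at every rational value of the parameter. Theorem 3 would give the same conclusion for any other curve carrying such a family, provided that its regulator satisfies an equation (3) with a non-exact differential of the second kind.
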